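\documentclass[reqno,12pt]{amsart}
\usepackage[left=1.2in,right=1.2in,top=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\R}{\mathbb R}

\title[Sharp Liouville theorem for elliptic equations]{Sharp Liouville theorem and classification for elliptic equations involving the sum of the function and its gradient in $\mathbb R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $\Delta v+v^p+M|\nabla v|^q=0$ in $\R^n$, with $n\ge3$ and $q=\frac{2p}{p+1}$, for all $p>1$ and all $M\in\R$. There is a number $M^*(n,p)$, with the sign of $p-\frac{n+2}{n-2}$, such that a positive solution exists if and only if $M\le M^*$. For $M=M^*$ the positive solution is unique up to translation and scaling. No symmetry, boundedness or decay is assumed. The proof rests on a differential identity built from the radial solution and on the maximum principle.
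\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper determines the exact range of the Liouville property for the equation
\begin{equation}\label{eq}
\Delta v+v^p+M|\nabla v|^q=0,\qquad q=\frac{2p}{p+1},
\end{equation}
in $\R^n$, where $n\ge3$, $p>1$ and $M\in\R$. Solutions are of class $C^2$. With this value of $q$, the equation is preserved by the scalings
\[
T_k[v](x)=k^{\frac2{p-1}}v(kx),\qquad k>0 .
\]

For $M=0$ we have the Lane--Emden equation. By Fowler \cite{F}, it has a positive radial solution in $\R^n$ exactly when $p\ge\frac{n+2}{n-2}$. Gidas and Spruck \cite{GS} excluded all positive solutions for $p<\frac{n+2}{n-2}$. Caffarelli, Gidas and Spruck \cite{CGS} showed that for $p=\frac{n+2}{n-2}$ every positive solution is radial about some point.

For $M<0$ the equation goes back to Chipot and Weissler \cite{CW}. Its radial solutions were examined further by Serrin and Zou \cite{SZ} and Voirol \cite{V}, among others. Without symmetry, the main known results are the following two, due to Bidaut-V\'eron, Garc\'ia-Huidobro and V\'eron and to Ma, Wu and Zhang.

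\begin{theorem}[Theorems C and E in \cite{BGV1}]\label{known1}
The only nonnegative solution of \eqref{eq} in $\R^n$ is $v\equiv0$ if
\[
p>1\quad\text{and}\quad M>\Big(\frac{p-1}{p+1}\Big)^{\frac{p-1}{p+1}}\Big(\frac{n(p+1)^2}{4p}\Big)^{\frac p{p+1}},
\]
and also if $1<p<\frac{n+2}{n-2}$ and $|M|$ is small enough in terms of $n$ and $p$.
\end{theorem}

\begin{theorem}[Theorem 1.4 in \cite{MWZ}]\label{known2}
The same conclusion holds if $1<p\le\frac{n+2}{n-2}$ and $M>0$.
\end{theorem}

See \cite{WZ} for a quasilinear extension, and Liang and Zhang \cite{LZ} for recent universal estimates when $M$ is large. These results do not locate the boundary of the Liouville range, either for $p>\frac{n+2}{n-2}$ or for $M<0$. The picture was incomplete even for radial solutions. For $p>\frac{n+2}{n-2}$, the paper \cite{BGV2} finds two values $\tilde M_{\min}\le\tilde M_{\max}$ at which a radial ground state decays like $r^{2-n}$. Radial ground states exist for $0<M<\tilde M_{\min}$ and do not exist for $M>\tilde M_{\max}$, and it is conjectured there that $\tilde M_{\min}=\tilde M_{\max}$.

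Let $w_M(r)$ be the radial solution of \eqref{eq} with $w_M(0)=1$ and $w_M'(0)=0$. Let $R(M)\in(0,\infty]$ be its first zero, and put
\[
M^*=M^*(n,p):=\inf\{M\in\R: R(M)<\infty\}.
\]
Our main result covers all values of the parameters.

\begin{theorem}\label{main}
Let $n\ge3$, $p>1$ and $q=\frac{2p}{p+1}$. Then $M^*$ is finite, and it is negative, zero or positive according as $p$ is less than, equal to or greater than $\frac{n+2}{n-2}$. Moreover:
\begin{itemize}
\item[(i)] if $M>M^*$, the only nonnegative solution of \eqref{eq} in $\R^n$ is $v\equiv0$;
\item[(ii)] if $M=M^*$, the positive solutions in $\R^n$ are exactly the functions
\begin{equation}\label{bubble}
v(x)=k^{\frac2{p-1}}\,w_{M^*}(k|x-x_0|),\qquad k>0,\ x_0\in\R^n;
\end{equation}
\item[(iii)] if $M<M^*$, then $w_M(|x|)$ is a positive solution in $\R^n$.
\end{itemize}
\end{theorem}

Part (i) contains Theorem \ref{known2}, and by (ii) and (iii) its range cannot be enlarged. Part (ii) extends the theorem of \cite{CGS} from the point $(p,M)=(\frac{n+2}{n-2},0)$ to the whole curve $M=M^*(n,p)$. The number $M^*$ is defined through an ordinary differential equation, and we do not give a closed formula for it.

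Theorem \ref{main} is the combination of the next three statements.

\begin{theorem}\label{thmA}
Suppose that $R(M)<\infty$. There is $C=C(n,p,M)$ such that every nonnegative solution of \eqref{eq} in a ball $B_\rho(x_0)$ satisfies
\[
v(x_0)+|\nabla v(x_0)|^{\frac2{p+1}}\le C\rho^{-\frac2{p-1}}.
\]
In particular, every nonnegative solution in $\R^n$ vanishes.
\end{theorem}

\begin{theorem}\label{thmB}
The number $M^*$ is finite and has the sign of $p-\frac{n+2}{n-2}$, and $R(M)<\infty$ if and only if $M>M^*$. If $M<M^*$, then $w_M(r)\ge c(1+r)^{-\frac2{p-1}}$ for some $c>0$. If $M=M^*$, then $-rw_M'/w_M\to\max\{n-2,\frac2{p-1}\}$ as $r\to\infty$.
\end{theorem}

Thus for $p>\frac n{n-2}$ a radial ground state can decay like $r^{2-n}$ only when $M=M^*$. This proves the conjecture of \cite{BGV2} quoted above.

\begin{theorem}\label{thmC}
If $M=M^*$, every positive solution of \eqref{eq} in $\R^n$ has the form \eqref{bubble}.
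\end{theorem}

In \cite{MWZ} the Hessian is corrected by different multiples of $\Delta v$ in the direction of $\nabla v$ and in the orthogonal directions. Here the two corrections depend on $|\nabla v|/v^{(p+1)/2}$ and are read off from the radial solution, so that nothing is lost in the resulting identity. Comparing the gradient of a solution with that of a radial model is an idea of Kr\"oger \cite{K} and Bakry and Qian \cite{BQ}; recent versions for semilinear equations on manifolds are in \cite{EGM,S}. For equations with the product $v^p|\nabla v|^q$, sharp Liouville theorems were obtained by Lu \cite{L} and by Wu, Yan and Zhu \cite{WYZ1}. The latter use an explicit auxiliary function of the same general form as ours. The blow-up scheme for Theorem \ref{thmC} is modelled on that of Schoen for the Yamabe equation (see \cite{LiZhu}), with a maximum principle in place of the Pohozaev identity. Classifications without growth assumptions for other critical equations were recently obtained in \cite{Z,WYZ2}.

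The plan is as follows. Section \ref{s2} contains the differential identity. In Section \ref{s3} we show that radial solutions meet the conditions needed to use it. Section \ref{s4} proves Theorem \ref{thmA} by Young's inequality and a cut-off function. Theorems \ref{thmB} and \ref{thmC} are proved in Sections \ref{s5} and \ref{s6}, and two claims from Section \ref{s6} are verified in the appendix.

\section{Differential identity}\label{s2}

Throughout the paper
\[
\alpha=\frac2{p-1},\qquad \gamma=\frac1\alpha,\qquad \beta=1+\gamma=\frac{p+1}2,\qquad F(s)=e^{-2s}+Me^{-s/\beta}.
\]
Since $q>1$, the strong maximum principle shows that a nonnegative solution in a domain is either zero or positive. A positive solution $v$ is of class $C^3$ by Schauder theory, and is smooth where $\nabla v\ne0$. Its critical set has empty interior, because $\Delta v<0$ there. Put
\[
\varphi=-\log v,\qquad g=|\nabla\varphi|,\qquad \sigma=\log\frac{|\nabla v|}{v^\beta}=\log g+\gamma\varphi,
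\]
with $\sigma=-\infty$ at critical points. The quantity $\sigma$ is scale invariant. Away from the critical set, \eqref{eq} becomes
\begin{equation}\label{eqphi}
\Delta\varphi=g^2\big(1+F(\sigma)\big).
\end{equation}

Let $m\ge n$ be a real number, let $Y(s)$ be a smooth function on an open interval $I$, and set
\[
J=\beta+F-(m-1)Y .
\]
Functions of $s$ will be evaluated at $s=\sigma(x)$. With $\nu=\nabla\varphi/g$, define
\[
E=g^{-2}\nabla^2\varphi-(J-\gamma)\,\nu\otimes\nu-Y(\mathrm{Id}-\nu\otimes\nu),\qquad E_{11}=E(\nu,\nu).
\]

\begin{lemma}\label{identity}
On $\{\sigma\in I\}$ we have $\nabla\sigma-J\nabla\varphi=gE\nu$ and
\begin{equation}\label{id1}
\begin{aligned}
g^{-2}\operatorname{div}(\nabla\sigma-J\nabla\varphi)={}&(m-n)Y^2+(m-1)\big[JY'+Y(Y+J-\gamma)\big]\\
&+|E|^2-2|E\nu|^2+\big[2(m-2)Y+(m-1)Y'\big]E_{11}.
\end{aligned}
\end{equation}
Suppose in addition that on $I$
\begin{equation}\label{cond}
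Y>0,\qquad J>0,\qquad JY'=Y(\gamma-Y-J).
\end{equation}
Let $\tau'=1/J$ and $P=\log v+\tau(\sigma)$. Then $J\nabla P=gE\nu$ and
\begin{equation}\label{id2}
\Delta P=\frac{g^2}{J}\big[(m-n)Y^2+|E|^2\big]-A|\nabla P|^2+B\,\nabla\varphi\cdot\nabla P,
\end{equation}
where $A=2J+J'$ and $B=2(m-2)Y+(m-1)Y'-J'$.
\end{lemma}

\begin{proof}
Write $a=J-\gamma$, so that $1+F=a+(m-1)Y$. By \eqref{eqphi}, $\operatorname{tr}E=(m-n)Y$. Also
\[
\nabla\log g=g(a\nu+E\nu),\qquad \nabla\sigma=g(J\nu+E\nu).
\]
Hence $\nabla\sigma-J\nabla\varphi=gE\nu=\nabla\log g-a\nabla\varphi$. Bochner's formula gives
\[
\Delta\log g=g^{-2}\big(|\nabla^2\varphi|^2+\nabla\varphi\cdot\nabla\Delta\varphi\big)-2|\nabla\log g|^2,
\]
and we compute
\begin{align*}
g^{-4}|\nabla^2\varphi|^2&=|E|^2+a^2+(2m-n-1)Y^2+2(a-Y)E_{11},\\
g^{-4}\nabla\varphi\cdot\nabla\Delta\varphi&=2(1+F)(a+E_{11})+F'(J+E_{11}),\\
g^{-2}|\nabla\log g|^2&=a^2+2aE_{11}+|E\nu|^2,\\
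g^{-2}\operatorname{div}(a\nabla\varphi)&=a(1+F)+J'(J+E_{11}).
\end{align*}
Add the first two lines, and subtract the fourth and twice the third. Since $F'-J'=(m-1)Y'$, the result is \eqref{id1}.

Under \eqref{cond}, the first bracket in \eqref{id1} vanishes and $\nabla\sigma=J(\nabla P+\nabla\varphi)$. Therefore
\begin{gather*}
\operatorname{div}(\nabla\sigma-J\nabla\varphi)=J\Delta P+JJ'\big(|\nabla P|^2+\nabla\varphi\cdot\nabla P\big),\\
g^2|E\nu|^2=J^2|\nabla P|^2,\qquad g^2E_{11}=J\,\nabla\varphi\cdot\nabla P .
\end{gather*}
Inserting these in \eqref{id1} gives \eqref{id2}.
\end{proof}

\section{Conditions}\label{s3}

We now produce functions $Y$ satisfying \eqref{cond}. Let $w$ be the solution of
\begin{equation}\label{ode}
w''+\frac{m-1}rw'+|w|^p+M|w'|^q=0,\qquad w(0)=1,\quad w'(0)=0,
\end{equation}
and let $[0,R)$ be the largest interval on which it exists and is positive. For $m=n$ these are $w_M$ and $R(M)$. On $(0,R)$ we have $w'<0$, because $w''<0$ wherever $w'=0$. Moreover $w'$ is bounded, because $(w'^2)'\le C|w'|(1+w'^2)$ and $\int|w'|\le1$.

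If $R<\infty$, then $w(R)=0$, and $w'(R)<0$ by uniqueness. By continuous dependence, \emph{the condition $R<\infty$ is open in $(m,p,M)$.} If $R=\infty$, then $w'\to0$ since $w''$ is bounded, and \eqref{ode} forces $w\to0$.

In both cases $t=-\log w$ runs over $(0,\infty)$. Put
\[
s=\log\frac{|w'|}{w^\beta},\qquad Y=\frac{w}{r|w'|}=\frac{d\log r}{dt},\qquad h(s)=F(s)+1-(m-2)\gamma .
\]
With a dot for $d/dt$, equation \eqref{ode} becomes the planar system
\begin{equation}\label{sys}
\begin{aligned}
\dot s&=J=\beta+F(s)-(m-1)Y=h(s)+(m-1)(\gamma-Y),\\
\dot Y/Y&=\gamma-Y-J=(m-2)Y-1-F(s)=(m-2)(Y-\gamma)-h(s).
\end{aligned}
\end{equation}
Its equilibria in $\{Y>0\}$ are the points $(s,\gamma)$ with $h(s)=0$. In terms of $z=e^{-s/\beta}$,
\begin{equation}\label{hz}
h=z^{p+1}+Mz+1-(m-2)\gamma ,
\end{equation}
which is strictly convex in $z$. The solutions of \eqref{cond} are the pieces of orbits of \eqref{sys} on which $J>0$, written as graphs over $s$. For them
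\begin{equation}\label{logY}
(\log Y+s)'=\frac{\gamma-Y}{J}.
\end{equation}

\begin{lemma}\label{graphs}
Let $Y$ solve \eqref{cond}, and let $s_1\le\infty$ be the right end of its maximal interval.
\begin{itemize}
\item[(a)] $Y'\le-Y$ wherever $Y\ge\gamma$. Hence, once $Y\le\gamma$, we have $Y<\gamma$ afterwards. This happens if $s_1=\infty$.
\item[(b)] If $s_1<\infty$, then $J\to0$ and $Y\to Y_1\in(0,\gamma]$ as $s\to s_1$. In particular $h(s_1)\le0$.
\item[(c)] If $s_1=\infty$, then either $Y\to0$, exponentially in both $s$ and $t$, or $Y\to\frac1{m-2}$. In the second case $h<0$ for all large $s$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{logY}.

(b) Near $s_1$, either $Y>\gamma$ and $\log Y+s$ decreases, or $Y<\gamma$ and $\log Y+s$ increases. So $Y$ has a limit $Y_1\in(0,\infty)$, and $J\to0$ by maximality. If $Y_1>\gamma$, then $J'=h'-(m-1)Y'\to+\infty$. This is impossible for a positive function tending to $0$.

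(c) By (a), $Y$ and $J$ are bounded for large $s$, so $t\to\infty$. We have $\dot Y/Y=(m-2)Y-1+o(1)$. Fix $\varepsilon>0$. If $(m-2)Y\ge1+\varepsilon$ at a sufficiently late time, then $Y$ is unbounded, which is false. If $(m-2)Y\le1-\varepsilon$ at a sufficiently late time, then $Y\to0$ exponentially in $t$, and $\dot s\to\beta$. This gives the alternative.

By \eqref{hz}, $h$ has at most two zeros. If $h>0$ for large $s$, then $\gamma\le\frac1{m-2}$, and eventually $Y<\gamma$ and $\dot Y<0$ by \eqref{sys}. So $Y$ cannot tend to $\frac1{m-2}$.
\end{proof}

As $r\to0$ we have $w'=-\frac rm(1+O(r))$. Thus $s\to-\infty$, and along the orbit of $w$
\begin{equation}\label{start}
Y=\frac{e^{-2s}}m\big(1+O(e^s)\big),\qquad J=\frac{e^{-2s}}m\big(1+O(e^s)\big).
\end{equation}
The orbit therefore begins with a maximal solution $Y(s)$, $-\infty<s<s_1$, of \eqref{cond}. We call it the \emph{first arc}. On it we take $\tau(s)=t$, with $\tau(-\infty)=0$, and we regard $r$ as a function of $s$. Note that
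\begin{equation}\label{rY}
Ye^s=\frac1{rw^\gamma}=\frac{e^{\gamma\tau}}r .
\end{equation}

\begin{lemma}\label{firstarc}
If the first arc has $s_1<\infty$, then $s\le s_1$ along the whole orbit of $w$. We have $R<\infty$ if and only if $s_1=\infty$ and $Y\to0$.
\end{lemma}

\begin{proof}
Let $s_1<\infty$. If $Y_1=\gamma$, the first arc tends to an equilibrium and is the whole orbit. If $Y_1<\gamma$, the point $(s_1,Y_1)$ is reached at a finite time, at which
\begin{equation}\label{turn}
\dot s=0,\qquad \dot Y>0,\qquad \ddot s=-(m-1)\dot Y<0 .
\end{equation}
So the orbit enters the region $\{(s,y):s<s_1,\ y>Y(s)\}$. It cannot meet the first arc or its endpoint again, since it is not periodic. It cannot reach the ray $\{s=s_1,\ y>Y_1\}$, on which $\dot s<0$. Hence it stays in this region.

If $R<\infty$, then $s\to\infty$ and $Y\to0$ as $r\to R$, so $s_1=\infty$. Conversely, if $s_1=\infty$ and $Y\to0$, then $\log r=\int Y\,dt$ has a finite limit by Lemma \ref{graphs}(c).
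\end{proof}

\begin{lemma}\label{maxpr}
Let $\tau$ come from the first arc and let $v$ be a positive solution. Then $P=\log v+\tau(\sigma)$ is $C^2$ on the open set $\{\sigma<s_1\}$, critical points of $v$ included, and locally $\Delta P\ge-C|\nabla P|$ there. In particular $P$ obeys the strong maximum principle.
\end{lemma}

\begin{proof}
By \eqref{cond} and \eqref{start}, both $Y'$ and $J'=F'-(m-1)Y'$ have the form $-\frac2me^{-2s}(1+O(e^s))$. The leading terms in $A$ and $B$ cancel, and
\begin{equation}\label{AB}
|A|+|B|=O(e^{-s})\qquad\text{as }s\to-\infty .
\end{equation}
For small $\xi\in\R^n$ put $\Theta(\xi)=\tau(\log|\xi|)$. As $\xi\to0$,
\[
\nabla\Theta=\frac{\xi}{|\xi|^2J}=O(|\xi|),\qquad \nabla^2\Theta=\frac{\mathrm{Id}}{|\xi|^2J}-\frac{A\,\xi\otimes\xi}{|\xi|^4J^2}\to m\,\mathrm{Id}.
\]
So $P=\log v+\Theta(v^{-\beta}\nabla v)$ is $C^2$, and locally $|\nabla P|\le C|\nabla v|$. By \eqref{AB}, the fields $A\nabla P$ and $B\nabla\varphi$ are locally bounded. Now \eqref{id2} gives the inequality off the critical set, and it extends by continuity.
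\end{proof}

\section{Young inequality and cut-off functions}\label{s4}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $v>0$ and, after shrinking the ball slightly, that $v$ is a solution near $\overline B_\rho(x_0)$. By openness we can fix $m>n$ such that the solution of \eqref{ode} has $R<\infty$. By Lemma \ref{firstarc}, its first arc is defined on $\R$. So $P$ is defined and $C^2$ on the whole ball.

As $s\to+\infty$ we have $r\to R$ and $w'\to w'(R)\neq0$. Hence $Y$, $w$ and $e^{-s/\beta}$ are comparable, $J\to\beta$, and $Y',J'=O(Y)$. Together with \eqref{start} and \eqref{AB}, this gives on all of $\R$
\[
A-J\le C,\qquad B^2\le C\,\frac{Y^2}J,\qquad r^2J\le C .
\]
We have $g^2|E|^2/J\ge J|\nabla P|^2$, and by Young's inequality
\[
|B\,\nabla\varphi\cdot\nabla P|\le\frac{m-n}2\,\frac{g^2Y^2}J+C|\nabla P|^2 .
\]
Also $gY=v^\gamma e^\sigma Y=e^{\gamma P}/r(\sigma)$ by \eqref{rY}. Therefore \eqref{id2} yields
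\begin{equation}\label{KO}
\Delta P\ge c\,e^{2\gamma P}-C|\nabla P|^2 ,
\end{equation}
with $c,C>0$ depending only on $n,p,M$. By continuity this also holds at the critical points of $v$.

Let $\eta=\rho^2-|x-x_0|^2$. The function $P+\alpha\log\eta$ has an interior maximum, at which $|\nabla P|^2+\Delta P\le C\rho^2\eta^{-2}$ and $|\nabla P|^2\le C\rho^2\eta^{-2}$. By \eqref{KO}, $\eta^2e^{2\gamma P}\le C\rho^2$ at that point, and hence in the whole ball. Thus $e^{P(x_0)}\le C\rho^{-\alpha}$.

Finally, $w(1+e^{s/\beta})=w+|w'|^{1/\beta}$ is bounded, so
\[
e^P=ve^{\tau(\sigma)}\ge c\,v(1+e^{\sigma/\beta})=c\big(v+|\nabla v|^{1/\beta}\big). \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{s5}

From now on $m=n$. Suppose that $Y$ and $\tilde Y$ satisfy \eqref{logY} with $J=h+(n-1)(\gamma-Y)$ and $\tilde J=\tilde h+(n-1)(\gamma-\tilde Y)$ respectively. Subtracting the two equations gives
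\begin{equation}\label{compare}
\Big(\log\frac Y{\tilde Y}\Big)'=\frac{(\gamma-Y)(\tilde h-h)-h\,(Y-\tilde Y)}{J\tilde J}.
\end{equation}
The factor $\gamma-Y$ changes sign, so a direct comparison of two values of $M$ gives no sign. We shall translate one orbit so that $\tilde h-h$ changes sign at the same place.

\begin{lemma}\label{mono}
If the first arc for $M$ has $s_1=\infty$, then $R(M')<\infty$ for every $M'>M$.
\end{lemma}

\begin{proof}
Let $Y,J,h$ correspond to $M$, and $Y_{M'},h_{M'}$ to $M'$. If $h_{M'}>0$ everywhere, the conclusion follows from Lemmas \ref{graphs} and \ref{firstarc}. Otherwise let $s'$ be the smallest zero of $h_{M'}$.

Let $s_0$ be the unique point where $Y=\gamma$. On $(-\infty,s_0]$ we have
\[
h_{M'}>h=J+(n-1)(Y-\gamma)>0 .
\]
So $s'>s_0$, and there is $b\in(0,s'-s_0)$ with $h_{M'}(s_0+b)=h(s_0)$. Put $\tilde h(s)=h_{M'}(s+b)$ and $\tilde Y(s)=Y_{M'}(s+b)$, and let $(-\infty,\tilde s_1)$ be the interval of $\tilde Y$. Then $\tilde h>0$ on $(-\infty,s_0]$. By \eqref{hz}, with $z_0=e^{-s_0/\beta}$,
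\[
\tilde h-h=(1-e^{-2b})\,z\,(z_0^p-z^p).
\]
This has the sign of $s-s_0$, and so does $\gamma-Y$.

By \eqref{compare}, $D=\log(Y/\tilde Y)$ satisfies $D'\ge-\kappa hD$ for some positive continuous function $\kappa$. By \eqref{start}, $D\to2b>0$ as $s\to-\infty$. Hence $D>0$ on $(-\infty,\tilde s_1)$, and $D$ increases wherever $h<0$.

If $\tilde s_1<\infty$, Lemma \ref{graphs}(b) gives $\tilde J\to0$ and $\tilde h(\tilde s_1)\le0$, so $\tilde s_1>s_0$. But $\tilde J>J$ on $[s_0,\tilde s_1)$ and $J(\tilde s_1)>0$, a contradiction. So $\tilde s_1=\infty$.

If $\tilde Y$ did not tend to $0$, then by Lemma \ref{graphs}(c) both $\tilde Y$ and $Y$ would tend to $\frac1{n-2}$, and $h<0$ for large $s$. Then $D$ would be positive, eventually increasing and convergent to $0$, which is absurd. Thus $\tilde Y\to0$, and $R(M')<\infty$.
\end{proof}

The set $\{M:R(M)<\infty\}$ is open, and it contains all large $M$ by Theorem \ref{known1}. If $M$ is so negative that $\beta+F$ vanishes somewhere, then $s_1<\infty$ and $R(M)=\infty$. By Lemmas \ref{firstarc} and \ref{mono}, $M^*$ is finite and
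\begin{equation}\label{interval}
\{M:R(M)<\infty\}=(M^*,\infty).
\end{equation}

\begin{lemma}\label{threshold}
Let $M=M^*$. The first arc is the whole orbit, and one of the following holds.
\begin{itemize}
\item[(A)] $p\ge\frac n{n-2}$, $s_1=\infty$, $Y\to\frac1{n-2}$, and $h<0$ for large $s$.
\item[(B)] $p<\frac n{n-2}$, $s_1<\infty$, $Y\to\gamma$, $h(s_1)=0$, and $h'>0$ on $[s_1,\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $h(+\infty)=1-(n-2)\gamma$ is positive exactly when $p<\frac n{n-2}$. If $s_1=\infty$, then (A) follows from $R(M^*)=\infty$ and Lemmas \ref{graphs}(c) and \ref{firstarc}.

Let $s_1<\infty$. If $Y_1<\gamma$, then by \eqref{turn} $J$ takes negative values along the orbit. The same is true for $M$ near $M^*$. These $M$ have $s_1<\infty$ and $R(M)=\infty$, contrary to \eqref{interval}. So the orbit tends to the equilibrium $(s_1,\gamma)$. The linearization of \eqref{sys} there is
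\[
\begin{pmatrix}h'(s_1)&-(n-1)\\-\gamma h'(s_1)&(n-2)\gamma\end{pmatrix},\qquad\text{with determinant }-\gamma h'(s_1).
\]

Suppose that $h'(s_1)<0$. The eigenvalues are real, since otherwise the orbit would spiral and $s$ would not be monotone. They have the same sign, and this sign is negative because an orbit converges to the point. So the equilibrium is a hyperbolic sink. For $M$ near $M^*$ the orbit then stays near it for all large $t$, so $R(M)=\infty$. This again contradicts \eqref{interval}.

Suppose that $h'(s_1)=0$. Then $h\ge0$ everywhere by convexity in $z$. By \eqref{sys}, $Y$ decreases whenever $Y<\gamma$, so $Y\to\gamma$ forces $Y\ge\gamma$ throughout. Lemma \ref{graphs}(a) gives $Y-\gamma\ge\gamma(s_1-s)$, whereas $h=O((s_1-s)^2)$. Hence $J<0$ near $s_1$, a contradiction.

Thus $h'(s_1)>0$. Convexity in $z$ gives $h'>0$ on $[s_1,\infty)$, and so $h(+\infty)>0$.
\end{proof}

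\begin{proof}[Proof of Theorem \ref{thmB}]
We have proved \eqref{interval}, and Lemma \ref{threshold} gives the limit of $-rw'/w=1/Y$ for $M=M^*$. If $M<M^*$, then $s_1<\infty$ by Lemma \ref{mono}. By Lemma \ref{firstarc}, $(w^{-\gamma})'=\gamma e^s$ is bounded, so $w\ge c(1+r)^{-\alpha}$.

It remains to find the sign of $M^*$. By Fowler's result, $R(0)<\infty$ exactly when $p<\frac{n+2}{n-2}$. So $M^*<0$ exactly for these $p$.

If $p=\frac{n+2}{n-2}$, then $w_0=\big(1+\frac{r^2}{n(n-2)}\big)^{-\frac{n-2}2}$ and $e^s=r/n$. Hence $s_1=\infty$, and Lemma \ref{mono} gives $M^*=0$.

Let $p>\frac{n+2}{n-2}$ and suppose that $M^*=0$. By (A), $w=r^{2-n+o(1)}$ and $|w'|=r^{1-n+o(1)}$. The left side of the Pohozaev identity
\[
r^n\Big(\frac{w'^2}2+\frac{w^{p+1}}{p+1}\Big)+\frac{n-2}2r^{n-1}ww'=\Big(\frac n{p+1}-\frac{n-2}2\Big)\int_0^r\rho^{n-1}w^{p+1}\,d\rho
\]
then tends to $0$, while the right side does not. So $M^*>0$.
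\end{proof}

\begin{remark}
Since the condition $R<\infty$ is also open in $p$, we have $M^*(n,p)\to0$ as $p\downarrow\frac{n+2}{n-2}$. So for each $M>0$ the Liouville property persists beyond the Sobolev exponent.
\end{remark}

\section{Proof of Theorem \ref{thmC}}\label{s6}

In this section $M=M^*$ and $w=w_{M^*}$, which we also view as a function on $\R^n$. We call the functions \eqref{bubble} \emph{bubbles}. The cases (A) and (B) are those of Lemma \ref{threshold}. We write $P[v]=\log v+\tau(\sigma)$, where $\tau$ comes from the first arc. Note that $\tau\to\infty$ as $s\to s_1$; in case (B) we set $\tau=+\infty$ on $[s_1,\infty)$. For a bubble, $P[v]\equiv\log\max v$.

We use two standard tools.
\begin{itemize}
\item \emph{Local estimates.} If $v>0$ solves \eqref{eq} in $B_{2\rho}(x_0)$ and $\rho^\alpha v\le K$ there, then $v(x_0+\rho\,\cdot)/v(x_0)$ is bounded in $C^{2,1/2}(B_1)$ in terms of $n,p,K$. Indeed, since $q<2$, the interior gradient estimate \cite{LU} bounds $\rho^{\alpha+1}|\nabla v|$ in $B_{3\rho/2}(x_0)$. The rescaled equation is then linear with bounded coefficients, and the Harnack, $L^p$ and Schauder estimates \cite{GT} apply.

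\item \emph{Doubling} \cite{PQS}. Let $v$ be a positive entire solution and $Q=v^\gamma$. Call $y$ an \emph{$L$-point} if $Q\le2Q(y)$ in $B_{L/Q(y)}(y)$. For every $x$ there is an $L$-point $y$ with
\begin{equation}\label{doubling}
Q(y)\ge Q(x),\qquad |y-x|\le2L/Q(x).
\end{equation}
To find it, move repeatedly to a point of the ball where $Q$ has doubled; the process stops because $Q$ is locally bounded. If $y_k$ is an $L_k$-point of $v_k$, $L_k\to\infty$ and $\ell_k=v_k(y_k)^{-\gamma}$, then a subsequence of $\ell_k^\alpha v_k(y_k+\ell_k\,\cdot)$ converges in $C^2_{\rm loc}$ to a bounded positive entire solution.
\end{itemize}

\begin{lemma}\label{rigid}
If $v$ is a positive entire solution and $P[v]$ attains a finite maximum over $\R^n$, then $v$ is a bubble.
\end{lemma}

\begin{proof}
By Lemma \ref{maxpr}, $P[v]$ is constant, and after scaling $P[v]\equiv0$. Then $v=w(\rho)$ and $|\nabla v|=|w'(\rho)|$, where $\rho=r(\sigma)\ge0$ is continuous. On $\{\rho>0\}$ we thus have $|\nabla\rho|=1$, and $E=0$ by \eqref{id2}. These facts give $\nabla^2\rho=\rho^{-1}(\mathrm{Id}-\nu\otimes\nu)$, that is, $\nabla^2(\rho^2)=2\,\mathrm{Id}$.

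So on a component $U$ of $\{\rho>0\}$ we have $\rho^2=|x-x_0|^2+c$, and $c=0$ since $|\nabla\rho|=1$. As $\rho=0$ on $\partial U$, it follows that $U=\R^n\setminus\{x_0\}$.
\end{proof}

\begin{lemma}\label{modica}
Let $v$ be a positive entire solution with $\sup v=1$. Then $P[v]\le0$. If $v(x_k)\to1$, then $v(x_k+\cdot)\to w$ in $C^2_{\rm loc}$. In particular, a positive entire solution that attains its supremum is a bubble.
\end{lemma}

\begin{proof}
Fix $s_0<s_1$ with $h<0$ on $[s_0,s_1)$. For small $\varepsilon>0$, let $Y_\varepsilon$ solve \eqref{cond} with $Y_\varepsilon(s_0)=Y(s_0)-\varepsilon$. Then $Y_\varepsilon<Y$ and $J_\varepsilon>J$, so $Y_\varepsilon$ exists on $[s_0,s_1)$. By \eqref{compare} with $\tilde h=h$, the ratio $Y/Y_\varepsilon$ increases there.

In case (A), Lemma \ref{graphs}(c) now gives $Y_\varepsilon\to0$. In case (B), $J_\varepsilon$ does not tend to $0$ at $s_1$, and $h>0$ beyond $s_1$. So by Lemma \ref{graphs}(b),(c), $Y_\varepsilon$ exists on $[s_0,\infty)$ and tends to $0$. In both cases $J_\varepsilon\to\beta$ exponentially as $s\to\infty$.

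Let $\tau_\varepsilon$ be the continuous function that equals $\tau$ for $s\le s_0$ and has $\tau_\varepsilon'=1/J_\varepsilon$ for $s>s_0$. Put $P_\varepsilon[v]=\log v+\tau_\varepsilon(\sigma)$. Since $\tau_\varepsilon=s/\beta+O(1)$ as $s\to\infty$,
\begin{equation}\label{Peps}
C_\varepsilon^{-1}\big(v+|\nabla v|^{1/\beta}\big)\le e^{P_\varepsilon[v]}\le C_\varepsilon\big(v+|\nabla v|^{1/\beta}\big).
\end{equation}
As $\varepsilon\to0$ we have $\tau_\varepsilon\to\tau$ pointwise. For $s<s_1$ this is continuous dependence, and for $s\ge s_1$ it follows because $\tau_\varepsilon$ is increasing.

Let $\mathcal H$ be the closure in $C^2_{\rm loc}$ of the translates of $v$. By the local estimates, $\mathcal H$ is compact and $|\nabla v|\le Cv$. So by \eqref{Peps}, $P_\varepsilon[v]$ is bounded above, and $v$ stays away from $0$ along a maximizing sequence. Hence there is a positive $u\in\mathcal H$ with
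\[
P_\varepsilon[u](0)=\max P_\varepsilon[u]=\sup P_\varepsilon[v].
\]

We show that $\sigma(0)\le s_0$ for $u$. Otherwise, by \eqref{id2} and the strong maximum principle, $P_\varepsilon[u]$ is constant on the component of $\{\sigma>s_0\}$ containing $0$. Follow the curve of steepest descent of $u$ from $0$ with unit speed. Along it $u$ decreases, so $\sigma$ increases, and the curve remains in this component for all time. By \eqref{Peps} and $\sigma>s_0$, we have $|\nabla u|\ge c>0$ on the curve. Then $u$ becomes negative, a contradiction.

Let $\mu$ be the supremum of $P[u](0)$ over all positive $u\in\mathcal H$ with $\sigma(0)\le s_0$. For such $u$ we have $P[u](0)\le\log u(0)+\tau(s_0)$, so $\mu$ is finite and attained. We have shown that $P_\varepsilon[v]\le\mu$, and this bound passes to every positive $u\in\mathcal H$. Letting $\varepsilon\to0$ gives $P[u]\le\mu$ for all of them. By Lemma \ref{rigid}, a function realizing $\mu$ is a bubble. Its maximum is $e^\mu$, so $\mu\le0$.

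Finally, any limit $u$ of $v(x_k+\cdot)$ has $u(0)=1=\max u$ and $P[u]\le0=P[u](0)$. By Lemma \ref{rigid}, $u=w$.
\end{proof}

We must now show that a solution which is close to a bubble on a large ball is itself a bubble. The obstruction is the following.

\begin{lemma}\label{neck}
Let $v_k$ be positive entire solutions with $P[v_k]$ finite and $v_k\to w$ in $C^2_{\rm loc}$. Let $R_k\to\infty$ and $\delta>0$. Suppose that near $\partial B_\delta$ we have $v_k(R_kx)=w(R_k\rho_k(x))$, with $\rho_k\to\rho>0$ in $C^1$. Then $\max_{\partial B_\delta}|\nabla\rho|\ge1$.
\end{lemma}

\begin{proof}
For $x\in\partial B_\delta$, let $\hat s_k(x)$ be the value of $s$ on the orbit of $w$ at $r=R_k\rho_k(x)$. Then $\hat s_k\to s_1$ uniformly, and
\[
P[v_k](R_kx)=\tau\big(\hat s_k+\log|\nabla\rho_k|\big)-\tau(\hat s_k).
\]
The function $J=1/\tau'$ is bounded on every interval $[s_0,s_1)$. So if $|\nabla\rho|<1$ on $\partial B_\delta$, then $P[v_k]\le-c<0$ on $\partial B_{\delta R_k}$ for large $k$. But $P[v_k](0)\to0$, which contradicts Lemma \ref{maxpr}.
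\end{proof}

\subsection*{Case (A): $p\ge\frac n{n-2}$}
Here $P[v]$ is always finite. Since $rw'/w\to2-n$,
\begin{equation}\label{regvar}
w(Rr)/w(R)\to r^{2-n}\quad\text{in }C^1_{\rm loc}(0,\infty)\text{ as }R\to\infty .
\end{equation}
By \eqref{rY}, \eqref{logY} and Lemma \ref{graphs}(a), the function $r^\alpha w=(Ye^s)^{-\alpha}$ decreases to $0$ for large $r$.

\begin{claim}\label{claim1}
Let $v_k$ be positive entire solutions converging locally uniformly to a positive function $V$. There is $\theta>0$ such that $v_k\ge\theta w$ in $\R^n$ for all large $k$. If $V=w$, any $\theta\in(0,1)$ will do.
\end{claim}

\begin{lemma}\label{two}
There are no positive entire solutions $v_k$, points $z_k$ and numbers $\ell_k$ such that
\begin{itemize}
\item[(1)] $v_k\to w$ in $C^2_{\rm loc}$, and $v_k\le C$ in $B_{|z_k|/5}$;
\item[(2)] $\inf\ell_k>0$, $|z_k|/\ell_k\to\infty$, and $\ell_k^\alpha v_k(z_k+\ell_k\,\cdot)$ converges locally uniformly to a positive function.
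\end{itemize}
\end{lemma}

\begin{proof}
Suppose that they exist. Let $R_k$ be the largest radius not exceeding $|z_k|/10$ such that $v_k\le2w$ in $B_{R_k}$. Then $R_k\to\infty$. After passing to a subsequence, one of the following holds.
\begin{itemize}
\item[(I)] There are $y_k\in\partial B_{R_k}$ with $v_k(y_k)=2w(R_k)$ and $y_k/R_k\to y$, and $R_k^\alpha v_k\le C$ in $B_{R_k/2}(y_k)$.
\item[(II)] There are $z_k'$ and $\ell_k'$ satisfying (2), with $z_k'/R_k\to z'\in\R^n\setminus\{0\}$.
\end{itemize}
Indeed, if $R_k=|z_k|/10$, then (II) holds with $z_k,\ell_k$. Otherwise a touching point $y_k$ exists. If the bound in (I) fails, there are $x_k\in B_{R_k/2}(y_k)$ with $L_k=R_kv_k(x_k)^\gamma/8\to\infty$. By \eqref{doubling} we find $L_k$-points $z_k'$ with $R_k/4\le|z_k'|\le7R_k/4$ and $\ell_k'=v_k(z_k')^{-\gamma}=o(R_k)$. The bound in (1) gives $\inf\ell_k'>0$, so (II) holds.

Put $G_k(x)=v_k(R_kx)/w(R_k)$ and $\varepsilon_k=R_k^\alpha w(R_k)\to0$. Then
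\[
\Delta G_k+M\varepsilon_k^{q-1}|\nabla G_k|^q=-\varepsilon_k^{p-1}G_k^p\le0 .
\]
By \eqref{regvar} and the local estimates, we may assume that $G_k$ converges in $C^2_{\rm loc}(B_1\setminus\{0\})$ to a harmonic function. Extend the limit to $\R^n\setminus\{0\}$ by
\[
G(x)=\liminf_{k\to\infty,\ x'\to x}G_k(x')\in[0,\infty].
\]
By the stability of viscosity supersolutions under this limit \cite[Section 6]{CIL}, $G$ is superharmonic in $\R^n\setminus\{0\}$. By Claim \ref{claim1} and \eqref{regvar}, $H:=G-|x|^{2-n}\ge0$.

We check that $H\not\equiv0$. Under (I), the $G_k$ are equicontinuous near $y$, so $H(y)=1$. Under (II), let $\ell=\inf\ell_k'$. Claim \ref{claim1} and the monotonicity of $r^\alpha w$ give, when $|x-z_k'|$ is comparable to $R_k$ and $k$ is large,
\[
v_k(x)\ge\theta\,(\ell_k')^{-\alpha}w\big(|x-z_k'|/\ell_k'\big)\ge\theta\,\ell^{-\alpha}w\big(|x-z_k'|/\ell\big).
\]
So $G\ge c|x-z'|^{2-n}$, and $H$ is unbounded near $z'$.

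By the strong minimum principle, $H>0$ in $\R^n\setminus\{0\}$. By B\^ocher's theorem, $G=a|x|^{2-n}+H_0$ in $B_1\setminus\{0\}$, with $a\ge1$ and $H_0$ harmonic in $B_1$. If $a=1$, then $H_0=H$, so $H_0(0)>0$. The function $\rho=G^{-1/(n-2)}$ satisfies
\[
|\nabla\rho|=a^{-\frac1{n-2}}\Big(1-\frac{n-1}{n-2}\,\frac{H_0(0)}a|x|^{n-2}+O(|x|^{n-1})\Big)\quad\text{as }x\to0 .
\]
Whether $a>1$ or $a=1$, we get $|\nabla\rho|<1$ on a small sphere $\partial B_\delta$. By \eqref{regvar}, Lemma \ref{neck} applies with this $\rho$, and we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC} in case (A)]
First let $v$ be bounded, say $\sup v=1$. If $v$ is not a bubble, Lemma \ref{modica} gives $x_k\to\infty$ with $v_k=v(x_k+\cdot)\to w$. Taking $z_k=-x_k$ and $\ell_k=1$ contradicts Lemma \ref{two}. So bounded positive entire solutions are bubbles.

Now suppose that $v$ is unbounded, and fix $k\in\mathbb N$. By \eqref{doubling} there are $k$-points $y_0,y_1$ with $Q(y_1)>8Q(y_0)$. Assume that $k$-points $y_{j-1},y_j$ with $Q(y_j)>8Q(y_{j-1})$ have been found. Then
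\[
d_j:=|y_j-y_{j-1}|\ge k/Q(y_{j-1}).
\]
If some $x\in B_{d_j/4}(y_j)$ has $Q(x)>8Q(y_j)$, then \eqref{doubling} provides a $k$-point $y_{j+1}$ with $Q(y_{j+1})>8Q(y_j)$ and $d_{j+1}\le d_j/4+d_j/32\le d_j/2$. This cannot go on forever, since the $y_j$ would converge while $Q(y_j)\to\infty$. We thus obtain $k$-points $y=y^{(k)}$ and $z=z^{(k)}$ with
\begin{equation}\label{pair}
Q(y)>8Q(z),\qquad |y-z|\,Q(z)\ge k,\qquad Q\le8Q(y)\ \text{ in }B_{|y-z|/4}(y).
\end{equation}

Along a subsequence, the rescalings of $v$ about $y$ by $1/Q(y)$, and about $z$ by $1/Q(z)$, converge to bounded positive entire solutions. The first limit is a bubble, so after one further fixed translation and scaling we get $v_k\to w$. Let $z_k$ and $\ell_k$ be the point $z$ and the length $1/Q(z)$ in the coordinates of $v_k$. By \eqref{pair}, conditions (1) and (2) of Lemma \ref{two} hold for large $k$. This contradiction shows that $v$ is bounded.
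\end{proof}

\subsection*{Case (B): $p<\frac n{n-2}$}
Put $\Lambda=\gamma e^{s_1}$. Then $(w^{-\gamma})'\to\Lambda$ as $r\to\infty$. For any positive solution, $|\nabla v^{-\gamma}|=\gamma e^\sigma$.

\begin{claim}\label{claim2}
If a positive solution in a domain satisfies $\sigma\le s_1$ with equality at some point, then $\sigma\equiv s_1$. Every positive entire solution satisfies $\sigma<s_1$.
\end{claim}

\begin{proof}[Proof of Theorem \ref{thmC} in case (B)]
We first show that if positive entire solutions $v_k$ converge to $w$ in $C^2_{\rm loc}$, then $v_k$ is a bubble for large $k$. By Lemma \ref{modica}, it is enough to prove that $v_k\le2w$ in $\R^n$.

If this fails along a subsequence, let $R_k<\infty$ be the largest radius with $v_k\le2w$ in $B_{R_k}$. Then $R_k\to\infty$. By Claim \ref{claim2}, the functions
\[
u_k(x)=\frac{v_k(R_kx)^{-\gamma}}{\Lambda R_k}
\]
are $1$-Lipschitz, and $u_k(0)\to0$. A subsequence converges locally uniformly to a function $\rho$ with
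\begin{equation}\label{rho}
2^{-\gamma}|x|\le\rho(x)\le|x|\ \text{ in }\overline B_1,\qquad \min_{\partial B_1}\rho=2^{-\gamma}.
\end{equation}
By the local estimates, $T_{R_k}[v_k]=(\Lambda u_k)^{-\alpha}$ converges in $C^2_{\rm loc}(B_1\setminus\{0\})$. So $(\Lambda\rho)^{-\alpha}$ solves \eqref{eq} there, with $\sigma\le s_1$.

Since $w(Rr)^{-\gamma}/(\Lambda R)\to r$ in $C^1_{\rm loc}(0,\infty)$, Lemma \ref{neck} applies and gives $|\nabla\rho|=1$ at some point of $\partial B_{1/2}$. By Claim \ref{claim2}, $|\nabla\rho|\equiv1$ in $B_1\setminus\{0\}$. The gradient lines of $\rho$ are therefore straight. The descending line from a point $x$ with $|x|<1/2$ has length at most $\rho(x)\le|x|$. It cannot reach $\partial B_1$, so it ends at the origin. Thus all radii are gradient lines, and $\rho=|x|$ in $\overline B_1$. This contradicts \eqref{rho}.

Now let $v$ be a positive entire solution. If $v$ is bounded, Lemma \ref{modica} gives translated and scaled copies of $v$ converging to $w$, so $v$ is a bubble. In general, doubling gives such copies converging to a bounded positive entire solution, which we now know to be a bubble. After a fixed translation and scaling they converge to $w$, and again $v$ is a bubble.
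\end{proof}

\appendix
\section{Proof of claims in Section \ref{s6}}

We use the following comparison. Let $v$ be a positive entire solution. Suppose that $\psi\to0$ at infinity, that $\psi\le v$ on $\partial B_{r_0}$, and that
\begin{equation}\label{sub}
\Delta\psi+M|\nabla\psi|^q>0\quad\text{for }|x|>r_0 .
\end{equation}
Then $\psi\le v$ for $|x|\ge r_0$. Indeed, at a positive maximum of $\psi-v$ the gradients agree, and \eqref{sub} and \eqref{eq} would give $\Delta(\psi-v)>0$.

\begin{proof}[Proof of Claim \ref{claim1}]
Fix $\theta_0\in(0,1)$. Suppose first that $M<0$. We have
\[
\Delta(\theta w)+M|\nabla(\theta w)|^q=\theta w^p\big[\,|M|(1-\theta^{q-1})e^{qs}-1\big].
\]
Since $s\to\infty$ as $r\to\infty$, there is $r_0$ such that $\psi=\theta w$ satisfies \eqref{sub} for all $\theta\in(0,\theta_0]$. Choose such a $\theta$ with $\theta w<V$ on $\overline B_{r_0}$; if $V=w$, take $\theta=\theta_0$. The comparison gives $v_k\ge\theta w$ for large $k$.

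Suppose next that $M\ge0$. Then $p\ge\frac{n+2}{n-2}$, so $(n-2)p>n$ and $(n-1)q>n$. Since $w=r^{2-n+o(1)}$ and $|w'|=r^{1-n+o(1)}$, the positive function $-\Delta w$ is integrable. Hence $r^{n-2}w$ has a finite positive limit. Choose $r_0$ with
\[
w(r_0)(r_0/r)^{n-2}\ge\theta_0w(r)\quad\text{for }r\ge r_0,
\]
and $\theta_1>0$ with $\theta_1w<V$ on $\overline B_{r_0}$. As $v_k$ is superharmonic, comparison with a multiple of $|x|^{2-n}$ gives $v_k\ge\theta_0\theta_1w$ for large $k$. If $V=w$, both $\theta_0$ and $\theta_1$ can be taken arbitrarily close to $1$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim2}]
Use \eqref{id1} with $m=n$ and $Y=\gamma+\frac h{n-1}$, so that $J\equiv0$. Since $|E|^2\ge|E\nu|^2$, we obtain
\begin{equation}\label{sigma}
\Delta\sigma\ge g^2Yh-|\nabla\sigma|^2+\big[2(n-2)Y+h'\big]\nabla\varphi\cdot\nabla\sigma .
\end{equation}
Suppose that $\sigma\le s_1$. Since $h(s_1)=0$, near a point of equality the function $\psi=s_1-\sigma\ge0$ satisfies $\Delta\psi\le C(\psi+|\nabla\psi|)$. The strong maximum principle gives the first assertion.

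Now let $v$ be entire. Since $\alpha>n-2$, $(\alpha+1)q=\alpha+2$ and $q>1$, the function $c|x|^{-\alpha}$ satisfies \eqref{sub} for small $c>0$. Hence $v\ge c(1+|x|)^{-\alpha}$ for some $c>0$, and $g=e^\sigma v^\gamma\ge c^\gamma e^\sigma/(1+|x|)$.

For $s\ge s_1+\varepsilon$ we have $Yh\ge\gamma h(s_1+\varepsilon)>0$, while $Y$ and $h'$ are bounded. By Young's inequality, \eqref{sigma} gives
\begin{equation}\label{sigma2}
\Delta\sigma\ge c_\varepsilon\frac{e^{2\sigma}}{1+|x|^2}-C_\varepsilon|\nabla\sigma|^2\qquad\text{on }\{\sigma\ge s_1+\varepsilon\}.
\end{equation}

For $R\ge1$ let $\eta=1-|x|^2/R^2$, and consider a maximum point of $\eta e^\sigma$ in $B_R$. Either $\sigma<s_1+1$ there, or \eqref{sigma2} gives $e^{2\sigma}R^{-2}\le CR^{-2}\eta^{-2}$. In both cases $\eta e^\sigma\le C$, with $C$ independent of $R$. So $\sigma$ is bounded above.

Suppose that $\sup\sigma>s_1+\varepsilon$. For small $\delta>0$, the function $\sigma-\delta\log(1+|x|^2)$ attains its maximum at a point where $\sigma>s_1+\varepsilon$. There \eqref{sigma2} gives $c_\varepsilon e^{2s_1}\le C\delta$, with $C$ independent of $\delta$. This is false for small $\delta$, so $\sigma\le s_1$.

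If equality held somewhere, we would have $|\nabla v^{-\gamma}|\equiv\Lambda>0$ in $\R^n$. Then $v^{-\gamma}$ would become negative along a line of steepest descent, which is impossible.
\end{proof}

\end{document}
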